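# Fluctuation theorem and reciprocity for a deterministic shell motion, without the chaotic hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract:** *The Euler equations truncated to a thin momentum shell, forced on finitely many modes and reversibly thermostatted, are studied in the limit of many modes. With no chaotic hypothesis and no noise, the forced modes are proved to relax exponentially to a stationary state that obeys the fluctuation theorem. The Onsager matrix exists, is given by the Green–Kubo formula and is positive definite.*

## §1. Introduction. What is known.

Is there a deterministic fluid model in which the predictions of the chaotic hypothesis can be proved?

The hypothesis, [GC], allows one to treat a reversible chaotic system as a transitive Anosov system. Gallavotti, [G1], applied it to truncated Euler equations driven by a force $f$ and kept at fixed energy by a Gaussian thermostat, a class of models going back to [SJ]. He drew two conclusions.

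*(1) Fluctuation theorem:* let $\sigma$ be the phase space contraction rate, $\sigma_+>0$ its stationary mean, and $p\sigma_+$ its average over a time $\tau$. The stationary distribution $\pi_\tau$ of $p$ obeys the law found in [ECM]:

$$\lim_{\tau\to\infty}\frac1{p\tau\sigma_+}\log\frac{\pi_\tau(p)}{\pi_\tau(-p)}=1. \tag{1.1}$$

*(2) Reciprocity:* for motion restricted to a momentum shell, the derivatives $L_{\beta\beta'}$ of the mean velocity components with respect to the force components exist at $f=0$. They form a symmetric positive definite matrix, given by time integrals of equilibrium correlations. This part also used a conjecture on the dependence of the attractor on $f$.

The implications from hyperbolicity to (1) and (2) have since become theorems, [Ge], [GR], [R], and linear response is proved for the Lorentz gas, [CELS]. Fluctuation theorems also hold for many systems with noise, [LS], including some randomly forced dissipative PDEs, [JNPS]; see [CJPS] for a recent account. For deterministic fluid models there are numerical tests, [RS], [G2], and the transient identities [BK], [ES]. The latter hold for any reversible dynamics, and give neither relaxation nor a finite, nonzero $\sigma_+$. I know of no proof of (1) or (2) for such a model.

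Here both are proved for the shell equations of [G1] when the shell is *thin*, as is the shell of viscous modes in that paper. A sparse set of larger scale modes may be added and forced. The couplings are those of the Euler equations, and only the initial datum is random. The forced modes turn out to be Gaussian in the limit, with correlations determined by

$$\dot G(t)=-\int_0^tG(t-s)^2G(s)\,ds,\qquad G(0)=1. \tag{1.2}$$

We prove that $G$ decays exponentially, and this takes the place of the chaotic hypothesis.

The limit of many modes is taken at fixed force, before the long time limit. Some such limit is necessary: §7 shows that (2) is false at every fixed truncation.

Equation (1.2) is Kraichnan's direct interaction approximation in its simplest form, [K1]. It was obtained for random couplings in [K2], [Be], see also [HR], and associated with sparse couplings in [GK]. Dominance of the same "melonic" diagrams without disorder is known in other settings, [AR], and is studied for random resonant systems in [DELRV]. For the analogous equation of the SYK model, trees and moments are used in [RSS], and exponential decay is found numerically, [Do]. Rigorous decay for related spin glass equations relies on a dominant friction, [DGM]; (1.2) has no friction and no small parameter. The new ingredients here are the proof that (1.2) is exact for the Euler equations in a thin shell, at all times, and the proof of its decay.

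## §2. A thin shell model.

The fluid fills a periodic box of side $2\pi$. Let $K,w$ depend on a parameter $R$, and set

$$S=\{k\in\mathbb Z^3:\ K\le|k|<K+w\},\qquad w\to\infty,\quad w/K\to0\quad\text{as }R\to\infty. \tag{2.1}$$

The viscous shell of [G1] has $K=R^{3/4}$, $w\propto R^{1/2}$. Put $D=Kw^2$. Let $I=-I$ be any set of $o(D)$ lattice vectors with $0<|k|<K$, possibly empty, and let $\Lambda=S\cup I$.

The velocity fields $u=\sum_{k\in\Lambda}u_ke^{ik\cdot y}$, with $k\cdot u_k=0$ and $u_{-k}=\overline{u_k}$, form a real space $\mathcal V$ of dimension $n=2|\Lambda|$, with norm $|u|^2=\sum|u_k|^2$. On the sphere $|u|^2=n$ consider

$$\dot u=B(u)+f-\alpha u,\qquad \alpha=\frac{(f,u)}n,\qquad B(u)_k=-\frac i\Omega\,\Pi_k\sum_{q+q'=k}(u_q\cdot k)\,u_{q'}. \tag{2.2}$$

Here $k,q,q'\in\Lambda$, $\Pi_k$ projects orthogonally to $k$, and $\Omega^2=\frac{3\pi}4K^3w^2$. The radius of the sphere and the constant $\Omega$ only fix the units of velocity and time. For $I=\emptyset$ this is equation (6.1) of [G1] on the shell $S$.

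The field $B$ has zero divergence and $(u,B(u))=0$. So the normalized volume $\mu$ on the sphere is invariant when $f=0$; its averages are written $\langle\cdot\rangle$. For constant $f$ the motion is reversible under $u\to-u$. The contraction rate is

$$\sigma=(1-1/n)\,(f,u). \tag{2.3}$$

Fix $J$ distinct pairs $\pm k^j\in\Lambda$ with $|k^j|/K\to\kappa_j\in(0,1]$. They carry $4J$ real orthonormal coordinates $x_\beta=(e_\beta,u)$. If $\beta$ belongs to the pair $j$, set

$$a_\beta=a(\kappa_j),\qquad a(\kappa)=\kappa(4-\kappa^2)/3,\qquad\text{so that } a(1)=1. \tag{2.4}$$

The force is $f=\sum_\beta f_\beta(t)e_\beta$, with $f_\beta$ continuous, independent of $R$, and of any size. Write $u^f(t)$ for the solution of (2.2), and $x^f(t)$ for its coordinates $x_\beta$.

With $*$ denoting convolution on $[0,t]$, define $G=G_1$ and $G_a$ as the even functions that solve

$$\dot G_a=-a\,G^2*G_a,\qquad G_a(0)=1. \tag{2.5}$$

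Uniqueness follows from Gronwall's inequality, and global existence is shown in §3.

**Theorem 1:** *Let the initial datum have distribution $\mu$, and fix $T<\infty$.*

*(i) As $R\to\infty$, $x^0$ converges in law in $C[0,T]$ to a centered stationary Gaussian process $\xi$ with $\mathbb E\,\xi_\beta(t)\xi_{\beta'}(s)=\delta_{\beta\beta'}G_{a_\beta}(t-s)$.*

*(ii) The forced and unforced motions with the same initial datum satisfy*

$$\lim_{R\to\infty}\ \sup_{t\le T}\ \big\langle\,\big|x^f_\beta(t)-x^0_\beta(t)-(G_{a_\beta}*f_\beta)(t)\big|\,\big\rangle=0. \tag{2.6}$$

*(iii) For each $a\in(0,1]$, $G_a$ decays exponentially and $\int_0^\infty G_a=L/a$, where $L=(\int_0^\infty G^2)^{-1}$ satisfies $1.1<L<4/3$.*

The proof occupies §3–§5. Properties (1) and (2) are deduced in §6 and §7.

## §3. Triads and trees.

Constants $C,c$ do not depend on $R$, and $o(1)$ refers to $R\to\infty$. Fix $0<\kappa_0<\min\kappa_j$, and call $k$ *large* if $\kappa_0K\le|k|<K+w$. Let $\mathcal T(k)=\{q\in S:\ k-q\in S\}$.

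**Lemma 1:** *For all $k\ne0$, $|\mathcal T(k)|\le CK^2w^2/|k|$. For large $k$, the number of $q\in\mathcal T(k)$ whose azimuth around $k$ lies in an arc of length $\varphi$ is $(\varphi+o(1))K^2w^2/|k|$, uniformly in $k$ and in the arc.*

*Proof:* In the coordinates $r=|q|$, $r'=|k-q|$ and azimuth, the volume element is $|k|^{-1}rr'\,dr\,dr'\,d\varphi$, on the domain $|r-r'|\le|k|\le r+r'$. Center a unit cube at each lattice point. Within a cube, $r$ and $r'$ differ from their central values by less than $1$. For large $k$ the azimuth differs by $O(1/K)$, and the domain condition holds throughout the region considered. So the count is bounded above, and for large $k$ also below, by the volumes obtained on changing $w$ by $2$ and $\varphi$ by $O(1/K)$. ∎

In particular $cD\le|\mathcal T(k)|\le CD$ for large $k$.

The complexification of $\mathcal V$ is $H=\oplus_kH_k$, where $H_k$ consists of the fields $ve^{ik\cdot y}$ with $v\perp k$. Extend $(\cdot,\cdot)$ bilinearly. Define $V:H\to H\otimes H$, with symmetric values, by $(e,B(u))=2^{-1/2}(Ve,u\otimes u)$. By (2.2), $V$ sends $H_k$ into $\oplus_{q+q'=k}H_q\otimes H_{q'}$, with blocks

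$$V^{qq'}v=\frac i{\sqrt2\,\Omega}\big(\Pi_qk\otimes\Pi_{q'}v+\Pi_qv\otimes\Pi_{q'}k\big). \tag{3.1}$$

Let $V_0$ retain only the blocks with $q,q'\in S$.

**Lemma 2:** *Each block has norm at most $CD^{-1/2}$. Moreover $\|V\|\le C$ and $\|V-V_0\|\to0$. On $H_k$, uniformly for large $k$, $V^*V_0=V_0^*V_0=a(|k|/K)+o(1)$.*

*Proof:* A block has squared norm at most $2|k|^2/\Omega^2$, and different $H_k$ have orthogonal images. For each $k$, the operator $V-V_0$ has at most $2|I|$ blocks. With Lemma 1 this gives the first three claims.

Suppose $|q|=|q'|=K$, and let $\vartheta$ be the angle between $k$ and $q$, so that $\cos\vartheta=|k|/2K$. Let $\hat n$ be the unit normal to the triad. If $v\perp k$ lies in the plane of the triad, the two terms of (3.1) cancel. If $v=\hat n$, they are orthogonal and each has length $|k|\sin\vartheta$. Hence

$$\|V^{qq'}v\|^2=\Omega^{-2}|k|^2\sin^2\vartheta\,|v\cdot\hat n|^2.$$

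For $q,q'\in S$ the same formula holds up to $o(1/D)|v|^2$. By Lemma 1 there are $(2\pi+o(1))K^2w^2/|k|$ terms, over which $|v\cdot\hat n|^2$ averages to $(\frac12+o(1))|v|^2$. With $\kappa=|k|/K$, the sum is $\big(\frac43\kappa(1-\kappa^2/4)+o(1)\big)|v|^2$. ∎

*The Liouville operator.* Let $\gamma$ be the standard Gaussian measure on $\mathcal V$, and $\mathcal L=B\cdot\nabla$. For $\Psi\in H^{\otimes m}$, let $:\!\Psi\!:$ be the Wick ordering of $(\Psi,u^{\otimes m})$. Then $\|\!:\!\Psi\!:\!\|_\gamma\le\sqrt{m!}\,\|\Psi\|$, with equality for symmetric $\Psi$, and different orders $m$ are orthogonal in $L^2(\gamma)$. We use a standard type of decomposition, compare [GP]:

$$\mathcal L:\!\Psi\!:\ =2^{-1/2}\sum_i:\!V_i\Psi\!:\ -\ 2^{1/2}\sum_{i<j}:\!V^*_{ij}\Psi\!:\ , \tag{3.2}$$

where the subscripts indicate the factors acted upon.

To check (3.2), write $B_r=\sum b_{rss'}u_su_{s'}$ in real orthonormal coordinates, with $b$ symmetric in $s,s'$. Energy conservation says that the cyclic sum of $b_{rss'}$ vanishes. Together with $\operatorname{div}B=0$, this gives $\sum_sb_{rss}=0$. Substitute $u_s=\partial_s+\partial_s^*$, with the adjoint taken in $L^2(\gamma)$, and use these two identities. The result is

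$$\mathcal L=\sum b_{rss'}\big(\partial_s^*\partial_{s'}^*\partial_r-\partial_r^*\partial_s\partial_{s'}\big),$$

which is (3.2). Thus $\mathcal L$ is antisymmetric. By Lemma 2 it is bounded, uniformly in $R$, on polynomials of bounded degree.

*Trees.* Let $\theta$ be a finite planar rooted binary tree with $|\theta|$ leaves. Let $\bullet$ be the tree with one leaf, and $\theta^i$ the tree obtained by giving two children to the leaf $i$.

Label the vertices of $\theta$ at random. The root receives one of the vectors $\pm k^j$. The children of a vertex labeled $k$ receive $q$ and $k-q$, with $q$ uniform in $\mathcal T(k)$, independently of earlier choices. Denote this law by $\mathbb P$, the label of a vertex $v$ by $k_v$, and its direction by $\hat k_v$. The next lemma is where thinness is essential.

**Lemma 3:** *If two leaves $i,j$ are not siblings, then $\mathbb P(k_i+k_j\in\Lambda)\to0$.*

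*Proof:* Call two vertices incomparable if neither descends from the other. If incomparable vertices $v',v''$ are not siblings, one of them, say $v'$, has a parent $v$ that is not an ancestor of the other. Then $v$ is not the root, so $k_v\in S$. Condition on all labels except those strictly below $v$; this fixes $k_v$ and $k_{v''}$. By Lemma 1, $\hat k_{v'}$ is then within $o(1)$ of the circle of unit vectors at angle $\pi/3$ from $\hat k_v$, and its azimuth is asymptotically uniform.

It follows that, for any incomparable pair,

$$\lim_{\eta\to0}\limsup_{R\to\infty}\mathbb P\big(|\hat k_{v'}\times\hat k_{v''}|<\eta\big)=0. \tag{3.3}$$

Indeed, for non-siblings only a fraction $O(\eta)$ of the circle is within $O(\eta)$ of $\pm\hat k_{v''}$. For siblings the angle tends to $2\arccos(\kappa/2)$ for some $\kappa\in(0,1]$, and its sine is nonzero.

Now take $v'=i$, $v''=j$, and condition as above. The probability that $k_i+k_j\in I$ is at most $|I|/cD\to0$. The event $k_i+k_j\in S$ requires $\hat k_i\cdot\hat k_j=-\frac12+o(1)$, while

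$$\hat k_i\cdot\hat k_j=\tfrac12\hat k_v\cdot\hat k_j+\tfrac{\sqrt3}2|\hat k_v\times\hat k_j|\cos(\varphi-\varphi_0)+o(1),$$

with $\varphi$ the azimuth of $k_i$. So its conditional probability tends to $0$ uniformly on the event $|\hat k_v\times\hat k_j|\ge\eta$. Apply (3.3) to the incomparable pair $v,j$. ∎

Fix $\beta$ and put $a=a_\beta$. Define tensors by $\Psi_\bullet=e_\beta$ and $\Psi_{\theta^i}=(V_0)_i\Psi_\theta$; the order of the splittings is immaterial. Set

$$\Phi_\bullet=x_\beta,\qquad \Phi_\theta=a^{-1/2}\,2^{-(|\theta|-1)/2}:\!\Psi_\theta\!:\quad(\theta\neq\bullet),$$

and extend $\Phi$ linearly to finite combinations of trees.

Let $\mathcal K$ be the real Hilbert space with the trees as orthonormal basis. Let $\ell_a$ be the antisymmetric matrix whose only nonzero entries are

$$(\theta^i,\ell_a\theta)=-(\theta,\ell_a\theta^i)=\begin{cases}\sqrt a&\theta=\bullet,\\ 1&\theta\ne\bullet.\end{cases}$$

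**Lemma 4:** *For every $\theta$, $\|\mathcal L\Phi_\theta-\Phi_{\ell_a\theta}\|_\gamma\to0$. For $\theta\ne\bullet$ and every $\beta'$, $\|\partial_{\beta'}\Phi_\theta\|_\gamma\to0$.*

*Proof:* By linearity we may replace $e_\beta$ by its component in one of the two spaces $H_{\pm k^j}$. The leaf labels determine all labels, so $\Psi_\theta$ is an orthogonal sum over labelings. Each term has squared norm at most $(C/D)^{|\theta|-1}$, and each labeling has probability at least $(CD)^{-(|\theta|-1)}$. Hence the part of $\Psi_\theta$ carried by a set $\mathcal A$ of labelings has squared norm at most $C_\theta\,\mathbb P(\mathcal A)$.

Consider the terms of (3.2).

- By Lemma 2, $V_i\Psi_\theta=\Psi_{\theta^i}+o(1)$.
- If $i,j$ are siblings, Lemma 2 shows that $V^*_{ij}$ undoes their splitting up to $o(1)$. It produces a factor $a$ if their parent is the root, and a factor $1$ otherwise.
- If $i,j$ are not siblings, $V^*_{ij}$ annihilates all labelings with $k_i+k_j\notin\Lambda$. Since $\|V\|\le C$, Lemma 3 gives $V^*_{ij}\Psi_\theta=o(1)$.

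With the normalization of $\Phi_\theta$, these terms add up to $\Phi_{\ell_a\theta}+o(1)$.

Finally, $\partial_{\beta'}$ contracts one leaf with $e_{\beta'}$. This forces the label of that leaf to take one of two values, an event of probability $O(1/D)$ when $\theta\ne\bullet$. ∎

*The equation for $G$.* A tree with $m$ leaves has at most $2m$ neighbors under $\ell_a$. Therefore $g_m=(\bullet,\ell_a^m\bullet)$ satisfies $|g_m|\le C^mm!$. The odd $g_m$ vanish, and $(-1)^mg_{m+m'}=(\ell_a^m\bullet,\ell_a^{m'}\bullet)$ is a Gram matrix. By Hamburger's theorem there is a probability measure $\nu_a$ with $\int(i\lambda)^m\,d\nu_a=g_m$. The bound on $g_m$ gives it an exponential moment, so it is unique and symmetric. Define

$$G_a(t)=\int e^{i\lambda t}\,\nu_a(d\lambda). \tag{3.4}$$

This function is even and real analytic on $\mathbb R$, with Taylor series $(\bullet,e^{t\ell_a}\bullet)$.

A tree other than $\bullet$ is an ordered pair of trees, so $\mathcal K=\mathbb R\bullet\oplus(\mathcal K\otimes\mathcal K)$. The compression of $\ell_a$ to the second summand is $\ell'=\ell_1\otimes1+1\otimes\ell_1$. As formal power series, write $e^{t\ell_a}\bullet=G_a(t)\bullet+\psi(t)$. Then

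$$\dot G_a=-\sqrt a\,(\bullet\otimes\bullet,\psi),\qquad\dot\psi=\ell'\psi+\sqrt a\,G_a\ \bullet\otimes\bullet,\qquad\psi(0)=0.$$

Since $(\bullet\otimes\bullet,e^{t\ell'}\bullet\otimes\bullet)=G_1(t)^2$, eliminating $\psi$ gives (2.5) as an identity of Taylor series. By analyticity it holds for all $t$.

## §4. The statistics of the forced modes.

Let $Q_m=\mathcal L^mx_\beta$, a homogeneous polynomial of degree $m+1$. Lemma 4 and induction give $\|Q_m-\Phi_{\ell_a^m\bullet}\|_\gamma\to0$. Now $\Phi_\theta\perp x_\beta$ for $\theta\ne\bullet$, $\mathcal L$ is antisymmetric, and $\partial_{\beta'}$ is bounded on polynomials of bounded degree. Hence

$$\mathbb E_\gamma Q_mQ_{m'}\to(-1)^mg_{m+m'},\qquad\|\partial_{\beta'}Q_m-\delta_{\beta\beta'}g_m\|_\gamma\to0.$$

A homogeneous polynomial $F$ of degree $d$ satisfies $\mathbb E_\gamma F=\langle F\rangle\,\mathbb E_\gamma(|u|/\sqrt n)^d$. The last factor tends to $1$, and is at least $1$ for even $d$. Apply this to $Q_mQ_{m'}$, to $\partial_{\beta'}Q_m$ and to its square. For every real polynomial $P$ we obtain

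$$\big\langle(P(\mathcal L)x_\beta)^2\big\rangle\to\int|P(i\lambda)|^2d\nu_a,\qquad\Big\langle\Big(\partial_{\beta'}P(\mathcal L)x_\beta-\delta_{\beta\beta'}\!\int\! P(i\lambda)\,d\nu_a\Big)^2\Big\rangle\to0. \tag{4.1}$$

The same comparison gives $\langle e^{(v,u)}\rangle\le e^{|v|^2/2}$ for all $v\in\mathcal V$.

To use (4.1) along the forced motion we need a density bound. The argument is Cruzeiro's, [Cr].

**Lemma 5:** *Let $\rho_t$ be the density of $u^f(t)$ with respect to $\mu$, and $\bar f=\sup_{t\le T}|f(t)|$. For $t\le T$ and real $z$,*

$$\langle\rho_t^2\rangle^{1/2}\le e^{T^2\bar f^2},\qquad\Big\langle\exp z\int_0^t\sigma\Big\rangle\le e^{(1+z^2)T^2\bar f^2}, \tag{4.2}$$

*where $\sigma$ is integrated along the motion.*

*Proof:* Let $M=\sup_{t\le T}\langle\rho_t^2\rangle^{1/2}$, which is finite for each $R$. The Jensen and Schwarz inequalities give

$$\Big\langle\exp z\int_0^t\sigma\Big\rangle\le\frac1t\int_0^t\big\langle\rho_s\,e^{zt(1-1/n)(f(s),u)}\big\rangle\,ds\le Me^{z^2T^2\bar f^2}.$$

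Since $\rho_t(u^f(t))=\exp\int_0^t\sigma$, the left side equals $\langle\rho_t^2\rangle$ when $z=1$. Thus $M^2\le Me^{T^2\bar f^2}$, and both bounds follow. ∎

*Proof of Theorem 1(ii).* Polynomials are dense in $\mathcal E=L^2((1+\lambda^2)\nu_a)$, because this measure has an exponential moment. Let $P_s(i\lambda)$ be the projection of $e^{i\lambda s}$, in $\mathcal E$, on the polynomials of degree at most $N$. The coefficients of $P_s$ are real, by the symmetry of $\nu_a$, and are $C^1$ in $s$. Also $P_0=1$.

The curve $s\mapsto e^{i\lambda s}$ is $C^1$ in $\mathcal E$. So the projections converge to it, together with their $s$-derivatives, uniformly on $[0,T]$. Put $Z_s(z)=zP_s(z)-\partial_sP_s(z)$. There are then $\varepsilon_N\to0$ such that, for $s\le T$,

$$\|Z_s(i\lambda)\|_{L^2(\nu_a)}\le\varepsilon_N,\qquad\Big|\int P_s(i\lambda)\,d\nu_a-G_a(s)\Big|\le\varepsilon_N. \tag{4.3}$$

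Let $Y_s=P_s(\mathcal L)x_\beta$. By (2.2),

$$\frac d{ds}Y_{t-s}(u^f(s))=\Big[Z_{t-s}(\mathcal L)x_\beta+\sum_{\beta'}f_{\beta'}(s)\,\partial_{\beta'}Y_{t-s}-\alpha\,u\cdot\nabla Y_{t-s}\Big](u^f(s)).$$

Fix $N$ and let $R\to\infty$. The last term tends to $0$ in $L^2(\mu)$, since $|\alpha|\le\bar f/\sqrt n$ and $u\cdot\nabla Q_m=(m+1)Q_m$. By (4.1) and (4.3), the other two terms differ in $L^2(\mu)$ from the constant $G_a(t-s)f_\beta(s)$ by at most $(1+\bar f)\varepsilon_N+o(1)$. These bounds are uniform in $s,t$, because only finitely many $Q_m$ occur, with bounded coefficients.

By Lemma 5, $\langle|F(u^f(s))|\rangle\le e^{T^2\bar f^2}\langle F^2\rangle^{1/2}$ for any $F$. Integrating over $s\in[0,t]$ therefore gives

$$\limsup_{R\to\infty}\,\sup_{t\le T}\big\langle\big|x_\beta^f(t)-Y_t(u(0))-(G_a*f_\beta)(t)\big|\big\rangle\le C\varepsilon_N,$$

with $C$ independent of $N$. The function $Y_t$ does not depend on $f$. Subtract the same estimate for $f=0$, and let $N\to\infty$. ∎

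*Proof of Theorem 1(i).* The Jacobian of a diffeomorphism of the sphere has mean $1$. This is the transient identity $\langle\exp-\int_0^T\sigma\rangle=1$ of [BK], [ES]. Put

$$X_f=\sum_\beta\int_0^Tf_\beta\,x^0_\beta\,dt,\qquad v_f=\sum_\beta\int_0^T\!\!\int_0^Tf_\beta(t)\,G_{a_\beta}(t-s)\,f_\beta(s)\,ds\,dt.$$

By (ii), $\int_0^T\sigma-X_f-v_f/2\to0$ in probability. The variables $\exp-\int_0^T\sigma$ are bounded in $L^2$ by (4.2). So are the $e^{-X_f}$, by Jensen's inequality and the invariance of $\mu$. Uniform integrability turns the transient identity into $\langle e^{-X_f}\rangle\to e^{v_f/2}$.

This holds for every real multiple of every continuous $f$. So each $X_f$ is asymptotically centered Gaussian with variance $v_f$. Finally, $\langle|x_\beta^0(t)-x_\beta^0(s)|^2\rangle\le(t-s)^2\langle Q_1^2\rangle\le C(t-s)^2$, which gives tightness in $C[0,T]$. The laws of the $X_f$ identify the limit. ∎

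## §5. Decay of correlations.

We prove Theorem 1(iii). Up to its first zero, $G$ will be bounded by a Gaussian. That bound is sharp enough to control everything that happens afterwards.

Let $t_*\le\infty$ be the first positive zero of $G$. By (1.2), $G$ is strictly decreasing on $[0,t_*)$.

**Lemma 6:** *$G(t)\le e^{-t^2/2}$ for $0\le t<t_*$.*

*Proof:* By (1.2),

$$r(t)\stackrel{def}=-\frac{\dot G(t)}{t\,G(t)}=\int_0^1\frac{G(ty)^2\,G(t(1-y))}{G(t)}\,dy. \tag{5.1}$$

The equation also gives $G=1-\frac{t^2}{2!}+\frac{3t^4}{4!}-\frac{17t^6}{6!}+O(t^8)$. Hence $r=1+t^4/60+O(t^6)$, and $\dot r>0$ for small $t>0$.

Suppose that $\dot r$ has a first zero $t\in(0,t_*)$. On $[0,t]$ both $r(s)$ and $s\,r(s)$ increase, so $G$ is log-concave there. Put $g(y)=G(ty)$ and differentiate (5.1):

$$\begin{aligned}\dot r(t)&=\frac t{G(t)}\int_0^1g(y)^2g(1-y)\big[r(t)-2y^2r(ty)-(1-y)^2r(t(1-y))\big]dy\\&\ge\frac{t\,r(t)}{G(t)}\int_0^1(2y-3y^2)\,g(y)^2g(1-y)\,dy.\end{aligned}$$

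Folded at $y=1/2$, the last integral equals

$$\int_0^{1/2}(2y-3y^2)\,g(y)g(1-y)\,[g(y)-g(1-y)]\,dy+\int_0^{1/2}(6y-6y^2-1)\,g(y)g(1-y)^2\,dy.$$

The first term is positive because $g$ decreases. In the second, $6y-6y^2-1$ is increasing and has integral $0$ on $[0,\frac12]$. The factor $g(y)g(1-y)$ is nondecreasing there by log-concavity, and $g(1-y)$ is increasing. So the second term is nonnegative, by Chebyshev's integral inequality.

Thus $\dot r(t)>0$, a contradiction. Hence $r\ge1$ on $(0,t_*)$, which is the claim. ∎

Set $m_1=\int_0^{t_*}G$ and $m_2=\int_0^{t_*}G^2$. Lemma 6 gives

$$m_2\le\frac{\sqrt\pi}2,\qquad m_1m_2\le\frac\pi{2\sqrt2}<1.111<\frac{384}{343}. \tag{5.2}$$

**Lemma 7:** *$G$ decays exponentially, and $\int_0^\infty G^2\le\frac{49}{48}\cdot\frac{\sqrt\pi}2$.*

*Proof:* If $t_*=\infty$, this follows from Lemma 6. Otherwise, for $c\ge0$, let $A_c(t)=\int_0^te^{2cs}G(s)^2ds$. Integrating (1.2) up to $t_*$ gives

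$$\int_0^{t_*}G(s)\,A_0(t_*-s)\,ds=1. \tag{5.3}$$

The function $U(t)=G(t_*+t)$ solves

$$\dot U=-G^2*U-h,\qquad U(0)=0,\qquad h(t)=\int_0^{t_*}G(t_*+t-s)^2\,G(s)\,ds\ge0.$$

By (1.2), $-G*h$ solves the same linear problem, so $U=-G*h$.

Put $X(t)=m_1A_c(t_*+t)$. From (5.3) and $A_c\ge A_0$,

$$\int_0^te^{cs}h(s)\,ds\le\int_0^{t_*}G(s)\big[A_c(t_*+t-s)-A_c(t_*-s)\big]ds\le X(t)-1.$$

Young's inequality then gives $\int_0^te^{2cs}U^2\,ds\le A_c(t)\,(X(t)-1)^2$. Adding the contribution of $[0,t_*]$ and multiplying by $m_1$, we find

$$X\le e^{2ct_*}\big[m_1m_2+X(X-1)^2\big]. \tag{5.4}$$

At $X=8/7$ one has $X-X(X-1)^2=384/343$. By (5.2), for $c=0$ and for all small $c>0$, the value $8/7$ violates (5.4), and $X(0)<8/7$. Since $X$ is continuous, $X(t)<8/7$ for all $t$.

Thus $e^{ct}G\in L^2(0,\infty)$ for some $c>0$. Then $e^{ct}G^2\in L^1$, and (1.2) gives $e^{ct}\dot G\in L^2$. So $e^{ct}G$ is bounded. Finally, (5.4) with $c=0$ gives $A_0(\infty)\le m_2+A_0(\infty)/49$. ∎

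Lemma 7 yields $L>1.1$. By (3.4) and $\int\lambda^2d\nu_1=1$, we have $G\ge1-t^2/2$. Hence $\int_0^\infty G^2\ge8\sqrt2/15$, and $L<4/3$.

It remains to treat general $a$. By the exponential decay of $G$, the measure $\nu_1$ has a real analytic density $\varrho$, which is therefore positive almost everywhere. Let $\Sigma(z)$ be the Laplace transform of $G^2$. Then $\operatorname{Re}\Sigma(i\lambda)=\pi\int\varrho(\lambda')\varrho(\lambda-\lambda')\,d\lambda'>0$ for every real $\lambda$. By the Poisson formula, $\operatorname{Re}\Sigma>0$ on the whole half plane $\operatorname{Re}z\ge0$.

The function $\Sigma$ is bounded and analytic on $\operatorname{Re}z\ge-c$. Consequently $z+a\Sigma(z)$ has no zeros on some half plane $\operatorname{Re}z\ge-c_a$, with $0<c_a<\min(c,1)$. Its reciprocal is the Laplace transform of $G_a$, and differs from $1/(z+1)$ by $O(|z|^{-2})$. Shifting the inversion contour gives $|G_a(t)|\le C_ae^{-c_at}$. The value at $z=0$ gives $\int_0^\infty G_a=L/a$. This completes the proof of Theorem 1. ∎

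## §6. Applications. The fluctuation theorem.

From now on $f$ is constant and nonzero. The forced modes need not start in equilibrium. We take the initial distribution $\mu_\chi\propto\chi(x)\mu$, where $\chi\ge0$ is any bounded continuous function of the $x_\beta$, not identically zero. Set

$$\sigma_+=L\sum_\beta\frac{f_\beta^2}{a_\beta},\qquad p=\frac1{\tau\sigma_+}\int_{t_0}^{t_0+\tau}\sigma\,dt. \tag{6.1}$$

**Theorem 2:** *As $R\to\infty$ and then $t_0\to\infty$, the law of $p$ converges to a law that does not depend on $\chi$ and has mean $1$. Its density $\pi_\tau$ satisfies*

$$\frac1{p\tau\sigma_+}\log\frac{\pi_\tau(p)}{\pi_\tau(-p)}=1+O(\tau^{-1}),\qquad\text{uniformly in }p\ne0. \tag{6.2}$$

*Moreover there are $t_0(R),\tau(R)\to\infty$ such that, for every interval $\Delta$ with nonempty interior,*

$$\lim_{R\to\infty}\frac1{\tau(R)}\log\mu_\chi(p\in\Delta)=-\inf_{\Delta}\zeta,\qquad\zeta(p)=\frac{\sigma_+}4(p-1)^2. \tag{6.3}$$

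*In particular $\zeta(-p)-\zeta(p)=p\sigma_+$.*

*Proof:* By Theorem 1(i) and (ii), under $\mu$ the pair $(x(0),\tau\sigma_+p)$ converges in law to the Gaussian pair $(\xi(0),W)$, where

$$W=\sum_\beta f_\beta\int_{t_0}^{t_0+\tau}\Big(\xi_\beta(t)+f_\beta\int_0^tG_{a_\beta}(s)\,ds\Big)dt.$$

Replacing $\mu$ by $\mu_\chi$ weights the limit by $\chi(\xi(0))/\mathbb E\chi(\xi(0))$.

Let $t_0\to\infty$. By Theorem 1(iii), the mean of $W$ tends to $\tau\sigma_+$ and its covariance with $\xi(0)$ tends to $0$, both exponentially fast. So $W$ becomes independent of $\xi(0)$, and the weight drops out. The variance of $W$ does not depend on $t_0$, and equals

$$v_\tau=2\tau\sigma_+-2\sum_\beta f_\beta^2\int_0^\infty\min(t,\tau)\,G_{a_\beta}(t)\,dt=2\tau\sigma_++O(1).$$

It is positive, because each $\nu_a$ has a density. Hence $\pi_\tau$ is Gaussian with mean $1$ and variance $v_\tau/(\tau\sigma_+)^2$. The logarithm in (6.2) is then $2p(\tau\sigma_+)^2/v_\tau$, which proves (6.2).

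All the limit laws are continuous, so the distribution functions converge uniformly. For each integer $\tau$, choose $t_0\ge\tau$ and then $R_\tau$, increasing to infinity with $\tau$, so that for $R\ge R_\tau$ the distribution function of $p$ is within $e^{-\tau^2}$ of that of $\pi_\tau$. Take $\tau(R)=\tau$ for $R_\tau\le R<R_{\tau+1}$. Gaussian tail estimates give (6.3). ∎

## §7. Reciprocity.

**Theorem 3:** *The stationary currents $j_\beta=\lim_{t\to\infty}\lim_{R\to\infty}\int x_\beta^f(t)\,d\mu_\chi$ exist and do not depend on $\chi$. For every $f$,*

$$j_\beta=\sum_{\beta'}L_{\beta\beta'}f_{\beta'},\qquad L_{\beta\beta'}=\int_0^\infty\lim_{R\to\infty}\big\langle x^0_\beta(t)\,x^0_{\beta'}(0)\big\rangle\,dt=\frac L{a_\beta}\,\delta_{\beta\beta'}. \tag{7.1}$$

*So the Onsager matrix is finite, symmetric and positive definite, and $\sigma_+=\sum_\beta f_\beta j_\beta$.*

*Proof:* The variables $x^0_\beta(t)$ have uniformly bounded exponential moments. Theorem 1(i) therefore gives convergence of the correlations to $\delta_{\beta\beta'}G_{a_\beta}(t)$. With (2.6) it also gives

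$$\lim_{R\to\infty}\int x^f_\beta(t)\,d\mu_\chi=\frac{\mathbb E\,\chi(\xi(0))\,\xi_\beta(t)}{\mathbb E\,\chi(\xi(0))}+f_\beta\int_0^tG_{a_\beta}(s)\,ds.$$

By Gaussian regression, the first term is a constant times $G_{a_\beta}(t)$. Apply Theorem 1(iii). ∎

The order of the limits cannot be reversed. The reason is a helicity version of Marchioro's argument, [M]. It applies to every finite symmetric $\Lambda$, including the shells of [G1].

**Proposition:** *Fix $\Lambda$. Let $f\ne0$ be an eigenvector of* curl *on $\mathcal V$ with the largest eigenvalue $\lambda$. In every ergodic invariant distribution of (2.2), the mean of $(f,u)$ is $0$ or $\pm\sqrt n\,|f|$.*

*Proof:* Let $E=\lambda|u|^2-(u,\operatorname{curl}u)\ge0$. The field $B(u)$ is a multiple of the projection of $u\times\operatorname{curl}u$ on $\mathcal V$, so it conserves $E$. Since $\operatorname{curl}f=\lambda f$, we get $\dot E=-2\alpha E$.

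If $E>0$ almost surely, recurrence and the ergodic theorem applied to $\log E$ show that $\alpha$ has mean $0$. Otherwise $E=0$ almost surely. Then $\operatorname{curl}u=\lambda u$, so $B(u)=0$, and $(f,u)$ increases strictly except at the fixed points $\pm\sqrt n\,f/|f|$. ∎

A finite positive definite Onsager matrix would make this mean positive and of order $|f|^2$ for small $f$. Thus (2) fails at each fixed truncation, and the assumptions from which it was derived cannot hold literally. By Theorem 3 it holds in the limit of many modes, even for such forces. This agrees with the expectation, stated in [G1], that corrections to the predictions disappear in that limit.

*Remarks:*

(1) The symmetry of $L_{\beta\beta'}$ is the easy part of Theorem 3. Its substance is that the response exists and is finite and nonzero. By (2.4), the damping rate $1/L_{\beta\beta}$ of a forced mode is $\kappa(4-\kappa^2)/3L$. It is produced by the Euler nonlinearity alone, since the thermostat term vanishes in the limit.

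(2) The force is arbitrary on the scale of one thermal mode, but it leaves the shell as a whole in equilibrium. This is why $\zeta$ is quadratic. Forces large enough to sustain a cascade are not covered.

(3) Lemma 3 fails for the octave shells of [G1], and a full inertial range violates $|I|=o(D)$. For those models (1.1), and reciprocity in the limit of many modes, remain open. No rate of growth is claimed for $\tau(R)$ in (6.3).
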